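\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=1.08in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\fn}{\mathfrak n}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\db}{\bar\partial}
\newcommand{\HN}{\mathrm{HN}}

\title{Convergence of the Yang--Mills--Higgs Flow\\ on Reflexive Higgs Sheaves}
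\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a compact K\"ahler manifold, the Yang--Mills--Higgs flow of a reflexive
Higgs sheaf is known to converge along subsequences, modulo gauge, to the
double dual of the graded Harder--Narasimhan--Seshadri sheaf. We prove, on
any compact normal K\"ahler space, that the flow has finite length and
converges with no subsequence and no gauge transformations. The convergence
is smooth away from the singularities of the space and of the graded sheaf.
It holds globally in $L^2$ at the rate $t^{-1/2}\log t$, and the exponent
$1/2$ is optimal. On a K\"ahler manifold we also determine the bubbling set
and its multiplicities.
\end{abstract}

\tableofcontents

\section{Introduction}

Throughout, $(X,\omega)$ is a connected compact normal K\"ahler space of
dimension $n$, where $\omega$ is locally the restriction of a smooth K\"ahler
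form under an embedding. We fix a reflexive sheaf $\cE$ of positive rank and
a morphism $\theta:\cE\to\cE\otimes\Omega_X^1$ with $\theta\wedge\theta=0$.
Invariance of a subsheaf under $\theta$ is tested on the smooth locus. The
degree and slope of a torsion-free sheaf are computed on a resolution
$\pi:Y\to X$:
\[
 \deg\cF=\int_Yc_1(\pi^*\cF/\Tor)\wedge\frac{\pi^*\omega^{n-1}}{(n-1)!},
 \qquad \mu(\cF)=\frac{\deg\cF}{\rank\cF}.
\]
Choose a Harder--Narasimhan--Seshadri (HNS) filtration
\[
 0=\cE_0\subsetneq\cE_1\subsetneq\cdots\subsetneq\cE_m=\cE .
\]
Its terms are saturated and invariant, and its quotients
$Q_j=\cE_j/\cE_{j-1}$ are stable Higgs sheaves of nonincreasing slopes. Put
\[
 \Gr=\bigoplus_jQ_j,\qquad r_j=\rank Q_j,\qquad
 \lambda_j=\frac{2\pi\mu(Q_j)}{\Vol(X)},\qquad
 \lambda=\frac{2\pi\mu(\cE)}{\Vol(X)}.
\]
Let $X_0$ be the set of smooth points at which $\cE$ is locally free, and
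$U\subset X_0$ the set of smooth points at which $\Gr$ is locally free. Then
$\Sigma=X\setminus U$ is analytic of codimension at least two.

For a metric $h$ with Chern connection $\nabla_h=\partial_h+\db$ and curvature
$\Theta_h$, set $K_h=\ii\Lambda(\Theta_h+[\theta,\theta^{*h}])$. The heat flow
on $X_0$ is
\begin{equation}\label{eq:heat}
 h^{-1}\partial_th=-2\Phi,\qquad \Phi=K_h-\lambda\Id,\qquad h(0)=h_0 .
\end{equation}
We take $h_0$ to be induced by a smooth metric on a regularization of $\cE$,
and $h(t)$ to be a solution produced by the approximation scheme of Bando and
Siu \cite{BS}; see Proposition~\ref{prop:flow}. When $X$ is smooth, this is
the solution studied in \cite{LZZ16,JZ}. Solve $\dot g=-g\Phi$ with
$g(0)=\Id$. Then $g(t)$ is an isometry from $h(t)$ to $h_0$, and the pair
$\nabla_{A(t)}=g\nabla_{h(t)}g^{-1}$, $\theta(t)=g\theta g^{-1}$ satisfies the
Yang--Mills--Higgs (Y--M--H) flow \cite[Section~5.1]{JZ}:
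\begin{equation}\label{eq:ymh}
 \dot A=-(\partial_A-\db_A)(g\Phi g^{-1}),\qquad
 \dot\theta=-[g\Phi g^{-1},\theta(t)].
\end{equation}
We write $E(t)=\|\Phi(t)\|_{L^2}^2$ and
$E_{\HN}=\Vol(X)\sum_jr_j(\lambda_j-\lambda)^2$.

Bando and Siu conjectured, for $\theta=0$, that the subsequential limits of
this flow modulo gauge are given by $\Gr^{\vee\vee}$. On K\"ahler manifolds
this was proved for bundles in \cite{Das,DW04,Jacob,Sibley}, for reflexive
sheaves in \cite{LZZ18}, and for Higgs bundles in \cite{Wilkin,LZ11,LZ17}.
Jiang and Zhang \cite[Theorem~1.1]{JZ} recently proved it for reflexive Higgs
sheaves. Without Higgs fields, Jinnouchi \cite{Jin} identifies subsequential
limits for nef and big classes, which includes singular spaces. The
non-K\"ahler case is treated in \cite{CLZZ}.

More is known in two situations. For vector bundles on K\"ahler manifolds,
Daskalopoulos--Wentworth \cite{DW07} and Sibley--Wentworth \cite{SW} showed
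that the bubbling set is $\Sigma$ and computed its multiplicities. This gives
convergence on $U$ modulo gauge, without a rate. Curvature estimates on $U$
under additional hypotheses appear in \cite{CJ,LZZnote}. On Riemann surfaces,
where nothing bubbles, the flow itself converges \cite{Rade,Wilkin}. Finer
asymptotics in the absence of bubbling are obtained in \cite{HKKP,Lam}.

Our main theorem shows that the flow itself converges in every dimension,
whether or not it bubbles.

\begin{theorem}\label{thm:main}
There are an $h_0$-unitary connection $A_\infty$ and a Higgs field
$\theta_\infty$ on the smooth bundle underlying $\cE|_U$ with the following
properties.
\begin{enumerate}
\item For $t\geq2$,
\[
 \|A(t)-A_\infty\|_{L^2(U)}+\|\theta(t)-\theta_\infty\|_{L^2(U)}
 \leq\int_t^\infty\bigl(\|\dot A\|_{L^2}+\|\dot\theta\|_{L^2}\bigr)
 \leq\frac{C\log t}{\sqrt t}.
\]
\item For every compact $V\subset U$, integer $\nu\geq0$ and $\delta>0$,
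\[
 \|A(t)-A_\infty\|_{C^\nu(V)}+\|\theta(t)-\theta_\infty\|_{C^\nu(V)}
 \leq C_{V,\nu,\delta}\,t^{-1/2+\delta},\qquad t\geq2.
\]
\item The limit is unitarily isomorphic to the direct sum of the Higgs bundles
$Q_j|_U$ with Hermitian--Einstein metrics. Hence its reflexive extension to
$X$ is the Higgs sheaf $\Gr^{\vee\vee}$.
\item For $t\geq2$, we have $0\leq E(t)-E_{\HN}\leq Ct^{-2}(\log t)^2$.
\end{enumerate}
\end{theorem}

To our knowledge, (1), (2) and (4) are new even for vector bundles without
Higgs field on K\"ahler surfaces, as soon as $\Sigma\neq\varnothing$.

The powers of $t$ cannot be improved. On a flat torus with
$\omega=\ii\sum dz^\alpha\wedge d\bar z^\alpha$, take $\cE=\mathcal O^2$ and
$\theta=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)dz^1$. Then
$h(t)=\operatorname{diag}(y^{1/2},y^{-1/2})$ with $y=(1+4t)^{-1}$ solves
\eqref{eq:heat}. Here $\theta_\infty=0$ and $E_{\HN}=0$, while
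$|\theta(t)|=y^{1/2}$ and $|\Phi|^2=2y^2$. We do not know whether the
logarithms are needed in general.

The set $U$ cannot be enlarged within $X_0$ either. For smooth $X$, let $Z_i$
be the components of $\Sigma$ of codimension two, and let $m_i$ be the length
of $\Gr^{\vee\vee}/\Gr$ at the generic point of $Z_i$.

\begin{theorem}\label{thm:bubble}
Let $n\geq2$.
\begin{enumerate}
\item If $x\in\Sigma\cap X_0$ and $W\Subset X_0$ is a neighborhood of $x$, then
there is $c>0$ such that, for all large $t$,
\[
 \sup_W|\Theta_{A(t)}|\geq c\,\bigl(t/(\log t)^2\bigr)^{1/(n-1)}.
\]
\item Suppose that $X$ is smooth, and put
$e(A,\varphi)=|\Theta_A|^2+2|\partial_A\varphi|^2$. As $t\to\infty$,
\[
 e(A(t),\theta(t))\,dV\rightharpoonup e(A_\infty,\theta_\infty)\,dV
 +8\pi^2\sum_im_i\,[Z_i]\wedge\frac{\omega^{n-2}}{(n-2)!}
\]
as measures on $X$.
\end{enumerate}
\end{theorem}

In particular, the exceptional set of \cite{JZ}, which a priori depends on a
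sequence of times, always equals $\Sigma$. Theorem~\ref{thm:bubble} extends
the description of bubbling in \cite{SW} to reflexive sheaves and to Higgs
fields.

The proofs use a modified Donaldson functional $\cN$. Without Higgs fields it
is, up to normalization, Jacob's $P$-functional \cite{Jacob}, written through
Donaldson's decomposition along a filtration \cite{Don85}. We show that $\cN$
decays like $(\log t)^2/t$ by comparing the flow with explicit singular
metrics. This adapts the usual evolution variational inequality for convex
functionals. The decay controls the length of the flow. It also controls a
Bott--Chern form, and this excludes concentration of curvature on $U$. The use
of Bott--Chern forms and slicing to compute multiplicities comes from
\cite{DW07,SW}.

\subsection*{Organization of the paper}

Section~\ref{sec:reg} sets up the regularization, and Section~\ref{sec:flow}
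constructs the flow and the Hermitian--Einstein metrics on the $Q_j$. The
functional $\cN$ is introduced in Section~\ref{sec:functional}, and its decay
is proved in Section~\ref{sec:decay}. Section~\ref{sec:curv} gives uniform
estimates on $U$. Both theorems are proved in Section~\ref{sec:proof}.

\section{Regularization and cutoff functions}\label{sec:reg}

We write $\Delta=2\ii\Lambda\partial\db$, $\dv=-d^*$ and $dV=\omega^n/n!$.
Unless stated otherwise, functions are integrated over $U$ against $dV$. The
metric $he^s$ is $(v,w)\mapsto h(e^sv,w)$. Endomorphisms carry the
Hilbert--Schmidt norm.

Hironaka's resolution and flattening theorems give a composition of blowups
along smooth centers $\rho:Y_1\to X$, biholomorphic over $X_0$, with $Y_1$
smooth and $\rho^*\cE/\Tor$ locally free; compare \cite[Section~2]{JZ}. The
Higgs field pulls back and preserves torsion, so this quotient is a Higgs
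bundle. The initial metric $h_0$ is induced by any smooth metric on it.

Further blowups over $\Sigma$ give $\pi:Y\to X$ such that $D=\pi^{-1}(\Sigma)$
is a simple normal crossing divisor and all $\pi^*(\cE/\cE_j)/\Tor$ are
locally free. We identify $Y\setminus D$ with $U$. Put $\cB=\pi^*\cE/\Tor$.
The kernels of the surjections $\cB\to\pi^*(\cE/\cE_j)/\Tor$ filter $\cB$ by
Higgs subbundles. Their successive quotients $\mathcal R_j$ restrict to $Q_j$
on $U$.

We may arrange that $-\widetilde D$ is $\pi$-ample for an effective divisor
$\widetilde D$ with support $D$. Let $\sigma$ be its canonical section. For a
suitable metric on $\mathcal O(\widetilde D)$ and large $N$, the function
$\ell=-\log|\sigma|^2$ is at least $1$, and
\begin{equation}\label{eq:eta}
 \eta=N\omega-\ii\partial\db\ell
\end{equation}
extends from $U$ to a K\"ahler form on $Y$. If $\Sigma$ is empty, take
$\ell=1$. Fix a smooth nonincreasing function $\chi$ equal to $1$ on
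$(-\infty,0]$ and to $0$ on $[1,\infty)$. Then $\chi_L=\chi(\ell-L)$ has
compact support in $U$ and increases to $1$ as $L\to\infty$.

\begin{lemma}\label{lem:cutoff}
There are $c,C>0$ such that
\[
 (1+\Lambda\eta+|\Delta\ell|+|d\ell|^2)\,\omega^n\leq C\eta^n,\qquad
 \int_{\{\ell\geq L\}}\ell^2\eta^n\leq Ce^{-cL}.
\]
Consequently $\int\ell^2(|d\chi_L|^2+|\Delta\chi_L|)\to0$ as $L\to\infty$.
\end{lemma}

\begin{proof}
The first three terms are controlled by \eqref{eq:eta} and
$\pi^*\omega\leq C\eta$. Locally, $\ell$ is a smooth function plus a positive
combination of the $-\log|z_i|^2$, where $\{z_i=0\}$ are the components of
$D$. Each component has image of dimension at most $n-2$, so
$\pi^*\omega^{n-1}$ restricts to zero on it. Thus the smooth nonnegative form
$\ii\,dz_i\wedge d\bar z_i\wedge\pi^*\omega^{n-1}$ vanishes on $\{z_i=0\}$, and
is therefore $O(|z_i|^2)$. This bounds $|d\ell|^2\omega^n$. The second
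inequality holds because $e^{2c\ell}\in L^1(\eta^n)$ for small $c$.
\end{proof}

Fix any K\"ahler form $\eta'$ on $Y$, and put
$\omega_\epsilon=\pi^*\omega+\epsilon\eta'$ for $0<\epsilon\leq1$. The classes
of these forms are bounded, and
$\pi^*\omega^n\leq\omega_\epsilon^n\leq C\eta^n$. By
\cite[Theorem~2.1]{GPSS}, there are $p_0>2$ and $C$, independent of
$\epsilon$, such that
\begin{equation}\label{eq:sobolev}
 \|u-\bar u\|_{L^{p_0}(Y,\omega_\epsilon)}\leq C\|du\|_{L^2(Y,\omega_\epsilon)},
\end{equation}
where $\bar u$ is the mean of $u$.

\begin{lemma}\label{lem:mean}
\begin{enumerate}
\item Let $u\geq0$ be a bounded weak subsolution of the heat equation for
$0\leq t\leq\tau\leq1$, either on $(Y,\omega_\epsilon)$ or on $(U,\omega)$.
Then $\sup u(\tau)\leq C\tau^{-\kappa}\sup_t\|u(t)\|_{L^1}$, with $C$ and
$\kappa$ independent of $u,\tau,\epsilon$.
\item If $f\geq0$ is bounded and $\Delta f\geq-B$ on one of these manifolds,
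where $B\geq0$, then
$\sup f\leq C(1+B)\max\{\|f\|_{L^1},\|f\|_{L^1}^{1/(\kappa+1)}\}$.
\item Every bounded smooth function on $U$ with integral zero is the Laplacian
of a bounded smooth function.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is Moser's iteration based on \eqref{eq:sobolev}. On $U$, the Sobolev
inequality for compactly supported functions follows by letting
$\epsilon\to0$. Inserting $\chi_L^2$ justifies the integrations by parts, since
$u$ is bounded and $\int|d\chi_L|^2\to0$.

For (2), apply (1) to $(f-Bt)_+$ with
$\tau=\min\{1,\|f\|_{L^1}^{1/(\kappa+1)}\}$.

For (3), let $f$ be the given function. Solve
$\Delta_{\omega_\epsilon}\varphi_\epsilon=f-\bar f$ on $Y$ with
$\bar\varphi_\epsilon=0$. By \eqref{eq:sobolev}, the $\varphi_\epsilon$ are
bounded in $L^2$. By (2) applied to $|\varphi_\epsilon|$, they are uniformly
bounded. The means of $f$ tend to zero, so interior estimates give the
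solution as $\epsilon\to0$.
\end{proof}

\section{Heat flow and Hermitian--Einstein metrics}\label{sec:flow}

Let $\mathcal V$ be a bundle on $Y$ with a smooth metric $\widehat h$. We call
a smooth metric $h$ on $\mathcal V|_U$ \emph{moderate} if
$|\log(\widehat h^{-1}h)|\leq C\ell$ for some $C$.

\begin{lemma}\label{lem:interior}
Consider a solution of \eqref{eq:heat} on $B\times[t_1,t_2]$, where $B$ is a
ball. Suppose that, in some holomorphic frame, its matrix $H$ and the matrices
$H^{-1},\theta,\Phi$ are bounded. Then all derivatives of $H$ and $\theta$ on
smaller cylinders are bounded in terms of these bounds and the local geometry.
The estimates hold up to $t_1$ if all derivatives of $H(t_1)$ are bounded.
\end{lemma}

\begin{proof}
Cauchy's estimates apply to $\theta$. By \cite[Proposition~1]{BS}, bounds for
$H^{\pm1}$ and $\Lambda\db(H^{-1}\partial H)$ give interior $C^{1,\alpha}$
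bounds for $H$ at each time. Since $H$ is Lipschitz in time, $dH$ is H\"older
continuous in space and time. The flow has the form
$(\partial_t-\Delta)H=F(z,H,dH,\theta)$ with $F$ smooth, so the parabolic
Schauder estimates finish the proof.
\end{proof}

\begin{proposition}\label{prop:flow}
Let $\mathcal V$ be a Higgs bundle on $Y$. Let $h_\epsilon(t)$ be its heat flow
on $(Y,\omega_\epsilon)$ starting from $\widehat h$. Along a sequence
$\epsilon\to0$, these flows converge in
$C^\infty_{\mathrm{loc}}(U\times[0,\infty))$ to a heat flow $h(t)$ for
$\omega$. Every such limit satisfies
\begin{equation}\label{eq:tame}
 |\log(\widehat h^{-1}h(t))|\leq C(\ell+t),\qquad \sup_{t\geq1}\sup|\Phi(t)|<\infty .
\end{equation}
The same holds for a Higgs bundle on $Y_1$, with convergence on
$X_0\times[0,\infty)$.
\end{proposition}

\begin{proof}
The flows $h_\epsilon$ exist for all time \cite{Simpson}, and their Einstein
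constants converge. We have
$|\Phi_\epsilon(0)|\leq C_1(1+\Lambda_{\omega_\epsilon}\eta)$. This is uniformly
bounded in $L^1(\omega_\epsilon)$ and on compact subsets of $U$. The function
$|\Phi_\epsilon|$ is a subsolution of the heat equation, so its $L^1$ norm does
not increase. Lemma~\ref{lem:mean} then bounds it uniformly for $t\geq1$. The
local mean value inequality bounds it on compact subsets of $U$ for all
$t\geq0$.

Let $u=\log\tr\bigl((\widehat h^{-1}h_\epsilon)^{\pm1}\bigr)$. The computation
of \cite[Lemma~3.1]{Simpson} gives
$(\partial_t-\Delta_{\omega_\epsilon})u\leq2|\Phi_\epsilon(0)|$. By
\eqref{eq:eta},
$\Delta_{\omega_\epsilon}\ell\leq2nN-2\Lambda_{\omega_\epsilon}\eta$. Hence
\[
 (\partial_t-\Delta_{\omega_\epsilon})(u-C_1\ell)\leq C .
\]
Since $u-C_1\ell$ tends to $-\infty$ along $D$, the maximum principle gives
$u\leq C(\ell+t)$. Lemma~\ref{lem:interior} now yields the convergence.

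On $Y_1$ the same argument applies with the function $\ell_1$ attached to
$\rho$. Its poles lie over $X\setminus X_0$, so $\ell_1\leq C\ell$.
\end{proof}

From now on, $h(t)$ is such a limit for $\rho^*\cE/\Tor$. The proof of
Theorem~\ref{thm:main} uses nothing about it beyond \eqref{eq:heat} and
\eqref{eq:tame}.

Hermitian--Einstein metrics on singular K\"ahler spaces are studied in
\cite{CGNPPW,ZZZ}. We need a version with Higgs field and a growth bound, which
we deduce from Simpson's theorem.

\begin{proposition}\label{prop:HE}
Each $Q_j|_U=\mathcal R_j|_U$ has a moderate metric $k_j$ with
$K_{k_j}=\lambda_j\Id$.
\end{proposition}

\begin{proof}
Theorem~1 of \cite{Simpson} applies to a K\"ahler manifold with three
properties:
\begin{enumerate}
\item the volume is finite;
\item there is an exhaustion function with bounded Laplacian;
\item an estimate as in Lemma~\ref{lem:mean}(2) holds, and bounded subharmonic
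functions are harmonic.
\end{enumerate}
It concerns a Higgs bundle with a metric $k$ such that $K_k$ is bounded. The
analytic degree of a saturated Higgs subsheaf with orthogonal projection $p$ is
$\int(\tr(pK_k)-|(\db+\theta)p|^2)$. If the bundle is stable for this degree,
the theorem gives a metric $k'$, mutually bounded with $k$, such that
$\det k'=\det k$ and $K_{k'}$ is scalar.

We check these properties for $U$, which we may assume noncompact. Since
$\int|d\chi_L|^2\to0$, the manifold $U$ is parabolic, and bounded subharmonic
functions are constant. By \cite{HN}, on a noncompact parabolic Riemannian
manifold the complement of a nonpolar compact set carries a positive harmonic
function tending to infinity at infinity. Cutting it off near the compact set
gives the exhaustion function.

Let $k$ be the metric at time $1$ of a flow on $\mathcal R_j$ given by
Proposition~\ref{prop:flow}. It is moderate, and $K_k$ is bounded. Let
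$\cF\subset Q_j|_U$ be a saturated Higgs subsheaf of rank $r$. Near a point of
$\Sigma$, express $\cF$ in a generic frame of $Q_j$. The resulting meromorphic
coefficients extend across $\Sigma$ by Levi's theorem, because $X$ is normal.
Thus $\cF$ extends to a saturated Higgs subsheaf of $Q_j$.

Let $\mathcal L$ be the determinant of the corresponding saturated subsheaf of
$\mathcal R_j$, and give it a smooth metric. The natural map
$\iota:\mathcal L\to\bigwedge^r\mathcal R_j$ vanishes in codimension at least
two. Put $v=\log|\iota|_k^2$. The integrand of the analytic degree is
\[
 \ii\Lambda\Theta_{\mathcal L}-\tfrac12\Delta v .
\]
The distribution $\Delta v$ puts no mass on $\{\iota=0\}\cap U$, because $v$ is
locally quasi-plurisubharmonic. Since $k$ is moderate, $v\in L^1(\eta^n)$.
Lemma~\ref{lem:cutoff} gives $\int\chi_L\Delta v=\int v\Delta\chi_L\to0$. The
integrand is bounded above, so by monotone convergence the analytic degree is
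$\int\ii\Lambda\Theta_{\mathcal L}$. This equals $2\pi\deg\cF$, as divisors in
$D$ have degree zero.

Hence $Q_j$ is analytically stable. Simpson's theorem gives $K_{k'}=f\Id$,
where $f=\tr K_k/r_j$ is bounded and has mean $\lambda_j$. Take
$k_j=e^\varphi k'$, where $\varphi$ is a bounded solution of
$\Delta\varphi=2(f-\lambda_j)$.
\end{proof}

\section{A modified Donaldson functional}\label{sec:functional}

Let $h$ be a metric on $\cE|_U$. Denote by $P_j$ the orthogonal projection onto
$\cE_j$, and put
\[
 \Psi_h=\sum_j\lambda_j(P_j-P_{j-1})
 =\lambda_m\Id+\sum_{j<m}(\lambda_j-\lambda_{j+1})P_j .
\]
Write the induced metric on $Q_j$ as $h_j=k_je^{s_j}$. The orthogonal splitting
identifies $\cE|_U$ smoothly with $\Gr|_U$. In this splitting, the operator
$D''=\db+\theta$ becomes $D''_{\Gr}+\gamma$. Here $\gamma$ is a $1$-form with
blocks $\gamma_{ij}:Q_j\to Q_i$ for $i<j$. Define
\[
 q(k,ke^s)=\int_0^1(1-u)\,|D''s|^2_{ke^{us}}\,du,
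\]
\[
 \fn(h)=\sum_jq(k_j,h_j)+|\gamma|_h^2,\qquad
 \cN(h)=\int\fn(h)\in[0,\infty].
\]
Take a $k$-unitary frame in which $s=\operatorname{diag}(x_a)$, and put
$x_{ab}=x_a-x_b$. Then $|M|^2_{ke^{us}}=\sum e^{ux_{ab}}|M_{ab}|^2$. For real
$x$ we have
\begin{equation}\label{eq:elem}
 \Bigl(\int_0^1e^{ux/2}du\Bigr)^2\leq4\int_0^1(1-u)e^{ux}du,\qquad
 \int_0^1(1-u)e^{ux}du\geq\frac c{1+|x|}.
\end{equation}
The first inequality holds because its left side equals
$4\int_0^1\min\{u,1-u\}e^{ux}du$. For the second, integrate only over
$u\leq1/(2+2|x|)$.

Let $D'=\partial_h+\theta^{*h}$, and let $\Box=\ii\Lambda D''D'$ act on
endomorphisms. A variation $\xi=h^{-1}\delta h$ gives $\delta K_h=\Box\xi$, and
$\ii\Lambda(D'D''+D''D')=[K_h,\cdot\,]$. For self-adjoint $\xi$ and $\zeta$, the
Leibniz rule and the K\"ahler identities yield
\begin{align}
 \tr(\zeta\Box\zeta)&=|D''\zeta|^2-\tfrac14\Delta\tr\zeta^2,\label{eq:green1}\\
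 \tr(\zeta\Box\xi)+\tfrac12\Delta\tr(\zeta\xi)
 &=\tr\bigl(\xi(\Box\zeta-[K_h,\zeta])\bigr)+\dv\tr(\xi\nabla_h\zeta).
 \label{eq:green2}
\end{align}
Along a path $ke^{us}$ with mean curvature $K_u$, \eqref{eq:green1} becomes
\begin{equation}\label{eq:geodesic}
 \partial_u\tr(sK_u)=|D''s|^2_{ke^{us}}-\tfrac14\Delta\tr s^2 .
\end{equation}

The next lemma gives the first variation pointwise. The bound on its
divergence term is what allows us to work on the open manifold $U$.

\begin{lemma}\label{lem:variation}
For a variation $\xi=h^{-1}\delta h$, there is a real $1$-form $w$ with
\[
 \delta\fn(h)=\tr\bigl(\xi(K_h-\Psi_h)\bigr)+\dv w,\qquad
 |w|\leq C|\xi|_h\,\fn(h)^{1/2}.
\]
The constant depends only on $\rank\cE$.
\end{lemma}

\begin{proof}
\emph{The terms $q$.} Fix $j$, and abbreviate $k=k_j$, $s=s_j$. Put
$h_u=ke^{us}$ and $\xi_u=h_u^{-1}\delta h_u$. Then $\xi_0=0$, and $\xi_1$ is
the diagonal block $\xi^{(j)}$ of $\xi$. Also
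\[
 \delta s-\partial_u\xi_u=[s,\xi_u],\qquad
 \tr(s\xi_u)=\tfrac u2\,\delta\tr s^2 .
\]
Applying \eqref{eq:green2} with $\zeta=s$, the commutator terms cancel and we
get
\[
 \delta\tr(sK_u)-\partial_u\tr(\xi_uK_u)
 =-\tfrac u4\Delta\,\delta\tr s^2+\dv\tr(\xi_u\nabla_{h_u}s).
\]
By \eqref{eq:geodesic},
$\int_0^1\tr(sK_u)du=\lambda_j\tr s+q-\frac18\Delta\tr s^2$. Since
$\delta\tr s=\tr\xi^{(j)}$, integration in $u$ gives
\begin{equation}\label{eq:varq}
 \delta q=\tr\bigl(\xi^{(j)}(K_{h_j}-\lambda_j)\bigr)
 +\dv\int_0^1\tr(\xi_u\nabla_{h_u}s)\,du .
\end{equation}
In an eigenframe of $s$,
\[
 |\xi_u|^2_{h_u}=\sum_{a,b}
 \Bigl(\frac{2\sinh(ux_{ab}/2)}{x_{ab}}\Bigr)^2|(\delta s)_{ab}|^2 .
\]
This is nondecreasing in $u$, so $|\xi_u|_{h_u}\leq|\xi|_h$. Moreover,
$|\nabla_{h_u}s|_{h_u}\leq\sqrt2\sum e^{ux_{ab}/2}|(D''s)_{ab}|$. By
\eqref{eq:elem}, the last integral in \eqref{eq:varq} has norm at most
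$C|\xi|_hq^{1/2}$.

\emph{The term $\gamma$.} Work on $\cE_j$ with its induced metric, and let $P$
project onto $\cE_{j-1}$. The Gauss--Codazzi formula gives
\[
 \sum_{i<j}|\gamma_{ij}|^2=|D''P|^2=\tr(PK_{\cE_j})-\tr K_{\cE_{j-1}}.
\]
Let $\xi_{[j]}$ be the compression of $\xi$ to $\cE_j$. We have
$\delta P=P\xi_{[j]}(1-P)$ and
$\delta\tr K_{\cE_{j-1}}=-\frac12\Delta\tr(P\xi_{[j]})$. Hence
\eqref{eq:green2} with $\zeta=P$ yields
\[
 \delta|D''P|^2=\tr\bigl(\xi_{[j]}(\Box P+PK_{\cE_j}(1-P))\bigr)
 +\dv\tr(\xi_{[j]}\nabla P).
\]
To compute $\Box P$, replace $h$ by $he^{uP}$. This multiplies the lower
off-diagonal block of $D'$ by $e^u$ and changes nothing else. The mean
curvature is therefore affine in $e^u$, with linear coefficient $\Box P$. Its
constant term is block upper triangular, with diagonal
$K_{\cE_{j-1}}\oplus K_{h_j}$ and upper block $PK_{\cE_j}(1-P)$. Thus
\[
 \delta|D''P|^2=\tr(\xi_{[j]}K_{\cE_j})-\tr(\xi_{[j-1]}K_{\cE_{j-1}})
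 -\tr(\xi^{(j)}K_{h_j})+\dv\tr(\xi_{[j]}\nabla P),
\]
and $|\nabla P|\leq\sqrt2|\gamma|$. Add this to \eqref{eq:varq} and sum over
$j$.
\end{proof}

\begin{lemma}\label{lem:convex}
Let $\widetilde h$ and $h=\widetilde he^s$ be moderate metrics on $\cE|_U$.
Suppose that $\cN(\widetilde h)<\infty$ and that $K_h$ is bounded. Then
\[
 \cN(h)\leq\cN(\widetilde h)+\int\tr\bigl(s(K_h-\Psi_{\widetilde h})\bigr)<\infty .
\]
\end{lemma}

\begin{proof}
Since $|s|\leq C\ell$, the integral on the right converges absolutely; call it
$J$. Put $h_u=\widetilde he^{us}$, with projections $P_{j,u}$. By
\eqref{eq:geodesic},
\[
 \tr(sK_{h_u})\leq\tr(sK_h)+\tfrac{1-u}4\Delta\tr s^2 .
\]
If $v$ spans the fiber of $\det\cE_j$, then
$\tr(sP_{j,u})=\partial_u\log|v|^2_{h_u}$. The function $|v|^2_{h_u}$ is a sum
of exponentials in $u$ with nonnegative coefficients, so its logarithm is
convex. As $\lambda_j\geq\lambda_{j+1}$, it follows that
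$\tr(s\Psi_{h_u})\geq\tr(s\Psi_{\widetilde h})$.

Set $N_L(u)=\int\chi_L^2\fn(h_u)$. Lemma~\ref{lem:variation} and integration by
parts give
\[
 N_L'\leq\int\chi_L^2\tr\bigl(s(K_h-\Psi_{\widetilde h})\bigr)
 +C\int\ell^2|\Delta\chi_L^2|
 +C\Bigl(\int\ell^2|d\chi_L|^2\Bigr)^{1/2}N_L^{1/2}.
\]
By Lemma~\ref{lem:cutoff}, $N_L'\leq J+\varepsilon_L(1+N_L)$, where
$\varepsilon_L\to0$ is independent of $u$. Gronwall's inequality gives
$N_L(1)\leq\cN(\widetilde h)+J+o(1)$. Let $L\to\infty$.
\end{proof}

\begin{lemma}\label{lem:comparison}
For every $L\geq2$, there is a family of moderate metrics $\widetilde h(t)$,
$t\geq1$, with
\[
 \widetilde h^{-1}\partial_t\widetilde h=-2(\Psi_{\widetilde h}-\lambda\Id),\qquad
 \cN(\widetilde h(t))\leq Ce^{-cL},\qquad
 |\log(\widetilde h(1)^{-1}h(1))|\leq C(\ell+L).
\]
The constants $c,C>0$ are independent of $L$ and $t$.
\end{lemma}

\begin{proof}
Fix a smooth splitting $\cB\simeq\bigoplus\mathcal R_j$ of the filtration on
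$Y$. The off-diagonal part $\widehat\gamma$ of $D''$ is smooth on $Y$. Since
the $k_j$ are moderate, there is $C_0>0$ such that
$|\widehat\gamma|^2\leq Ce^{C_0\ell}\Lambda\eta$ in the metric $\bigoplus k_j$.

Let $\psi_L$ be a mollification of $x\mapsto\max\{x,L\}$. We take it constant
for $x\leq L-1$, with $0\leq\psi_L'\leq1$ and
$0\leq\psi_L-\max\{x,L\}\leq1$. Put $\phi=(C_0+1)\psi_L(\ell)$ and
\[
 \widetilde h(t)=\bigoplus_je^{\,j\phi-2(\lambda_j-\lambda)(t-1)}k_j .
\]
The first and third assertions are immediate. For $i<j$, the squared norm of
$\widehat\gamma_{ij}$ is multiplied by
$e^{(i-j)\phi-2(\lambda_i-\lambda_j)(t-1)}\leq e^{-\phi}$, and
$e^{C_0\ell-\phi}\leq e^{-L}$. The $j$th term $q$ equals
$\frac12r_jj^2|\db\phi|^2$. Therefore
\[
 \fn(\widetilde h(t))\leq Ce^{-L}\Lambda\eta
 +C|d\ell|^2\mathbf 1_{\{\ell\geq L-1\}}.
\]
Now apply Lemma~\ref{lem:cutoff}.
\end{proof}

\section{Energy identities and decay estimates}\label{sec:decay}

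Write $\cN(t)=\cN(h(t))$. By \eqref{eq:tame} and
Lemmas~\ref{lem:convex} and~\ref{lem:comparison}, this function is finite and
locally bounded on $[1,\infty)$. Define
\[
 \cI(t)=\int\bigl(|\nabla_h\Phi|^2+2|[\Phi,\theta]|^2\bigr)
 =\|\dot A\|_{L^2}^2+2\|\dot\theta\|_{L^2}^2 .
\]

\begin{lemma}\label{lem:identities}
We have $E(t)\geq E_{\HN}$ for $t\geq1$. For $1\leq t_1<t_2$,
\begin{align}
 2\int_{t_1}^{t_2}\cI\,dt&=E(t_1)-E(t_2),\label{eq:Eid}\\
 \int_{t_1}^{t_2}(E-E_{\HN})\,dt&\leq\cN(t_1)-\cN(t_2).\label{eq:Nid}
\end{align}
In particular, $E$ and $\cN$ are nonincreasing on $[1,\infty)$.
\end{lemma}

\begin{proof}
The flow satisfies the local identity
$(\Delta-\partial_t)|\Phi|^2=2|\nabla_h\Phi|^2+4|[\Phi,\theta]|^2$; see
\cite[Section~4]{JZ}. Integrate it against $\chi_L$. Since $\Phi$ is bounded
and $\int|\Delta\chi_L|\to0$, we obtain \eqref{eq:Eid}.

Fix $t\geq1$, and write $K=K_{h(t)}$ and $\Psi=\Psi_{h(t)}$. The variation
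$he^{uP_j}$ leaves every term $q$ unchanged. It multiplies $|\gamma_{ii'}|^2$
by $e^u$ when $i\leq j<i'$, and leaves the other blocks unchanged. Integrate
the formula of Lemma~\ref{lem:variation} against $\chi_L$. The divergence term
contributes at most $C\|d\chi_L\|_{L^2}\cN(t)^{1/2}$, which tends to zero.
Hence
\[
 \int\tr\bigl(P_j(K-\Psi)\bigr)=\sum_{i\leq j<i'}\int|\gamma_{ii'}|^2\geq0 .
\]
Taking $j=m$ gives $\int\tr(K-\Psi)=0$. It follows that
$b:=\int\tr(\Psi(K-\Psi))\geq0$, and
\[
 E-E_{\HN}=\int(|K|^2-|\Psi|^2)=\|K-\Psi\|_{L^2}^2+2b\geq0 .
\]
The same cutoff argument with the bounded variation $\xi=-2\Phi$ gives
\[
 \cN(t_1)-\cN(t_2)=2\int_{t_1}^{t_2}\!\!\int\tr\bigl(\Phi(K-\Psi)\bigr)\,dt
 =2\int_{t_1}^{t_2}\bigl(\|K-\Psi\|_{L^2}^2+b\bigr)\,dt .
\]
This proves \eqref{eq:Nid}.
\end{proof}

\begin{proposition}\label{prop:decay}
For $t\geq2$ and $0\leq\delta\leq1/4$,
\begin{equation}\label{eq:decay}
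 \cN(t)\leq\frac{C(\log t)^2}t,\qquad
 E(t)-E_{\HN}\leq\frac{C(\log t)^2}{t^2},\qquad
 \int_t^\infty\cI^{\frac{1-\delta}2}\leq\frac{C\log t}{t^{(1-3\delta)/2}} .
\end{equation}
\end{proposition}

\begin{proof}
Take $\widetilde h(t)$ from Lemma~\ref{lem:comparison}, and write
$h(t)=\widetilde h(t)e^{s(t)}$. The two evolution equations give
\[
 \tfrac14\partial_t\tr s^2
 =\tfrac12\tr\bigl(s(h^{-1}\partial_th-\widetilde h^{-1}\partial_t\widetilde h)\bigr)
 =-\tr\bigl(s(K_h-\Psi_{\widetilde h})\bigr).
\]
On bounded time intervals the right side is $O(\ell)$, so we may integrate
over $U$. Lemma~\ref{lem:convex} then yields
\[
 \frac14\frac d{dt}\int\tr s^2\leq\cN(\widetilde h(t))-\cN(t)\leq Ce^{-cL}-\cN(t).
\]
Integrate from $1$ to $T$. As $\cN$ is nonincreasing and
$\int\tr s(1)^2\leq CL^2$, we obtain
\[
 \cN(T)\leq Ce^{-cL}+\frac{CL^2}{T-1}.
\]
The choice $L=\max\{2,c^{-1}\log T\}$ proves the first estimate.

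By \eqref{eq:Nid} and the monotonicity of $E$, we have
$\frac t2(E(t)-E_{\HN})\leq\cN(t/2)$. This gives the second estimate.

Finally, \eqref{eq:Eid} gives $\int_t^{2t}\cI\leq Ct^{-2}(\log t)^2$. By
H\"older's inequality,
\[
 \int_t^{2t}\cI^{\frac{1-\delta}2}
 \leq t^{\frac{1+\delta}2}\Bigl(\int_t^{2t}\cI\Bigr)^{\frac{1-\delta}2}
 \leq Ct^{-\frac{1-3\delta}2}\log t .
\]
Summing over the intervals $[2^it,2^{i+1}t]$ proves the third estimate.
\end{proof}

\section{Curvature estimates away from the singular set}\label{sec:curv}

\begin{lemma}\label{lem:higgs}
On each compact subset of $U$, the functions $|\theta|_{h(t)}$ and
$|\Lambda\Theta_{h(t)}|$ are bounded uniformly for $t\geq1$.
\end{lemma}

\begin{proof}
In local coordinates write $\theta=\sum\theta_\alpha dz^\alpha$. The
$\theta_\alpha$ are holomorphic and commute, so $D''\theta_\alpha=0$. The
Bochner formula gives
\begin{equation}\label{eq:bochner}
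 \tfrac12\Delta|\theta_\alpha|^2=|\partial_h\theta_\alpha|^2
 +|[\theta^{*h},\theta_\alpha]|^2
 -\langle[K_h,\theta_\alpha],\theta_\alpha\rangle .
\end{equation}
A matrix $M$ with spectral radius $\varrho$ satisfies
$|M|^4\leq C(|[M^*,M]|^2+\varrho^4)$. This follows by homogeneity and
compactness, since a normal nilpotent matrix is zero. The eigenvalues of
$\theta_\alpha$ are locally bounded and do not depend on the metric. Hence
$f=|\theta_\alpha|^2$ satisfies $\Delta f\geq cf^2-C$ locally.

Let $\zeta$ be a cutoff function. At a maximum of $\zeta^2f$, this inequality
gives $c(\zeta^2f)^2\leq C(1+\zeta^2f)$. Thus $\theta$ is locally bounded, and
\eqref{eq:tame} then bounds $\Lambda\Theta_h$.
\end{proof}

Let $k=\bigoplus k_j$, and define the $(2,2)$-form
\[
 \tau_t=\tr(\Theta_{h(t)}\wedge\Theta_{h(t)})-\tr(\Theta_k\wedge\Theta_k).
\]

\begin{lemma}\label{lem:BC}
Let $V\subset U$ be compact. There are smooth $(1,1)$-forms $S_t$ on $U$ with
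\[
 \tau_t=d\partial S_t,\qquad \|S_t\|_{L^1(V)}\to0\quad(t\to\infty).
\]
In the $h(t)$-orthogonal splitting, $\partial S_t$ is the Chern--Simons form of
a path of connections from $\nabla_k$ to $\nabla_{h(t)}$.
\end{lemma}

\begin{proof}
We first control $s_j$ up to a constant. Let $W\Subset U$ be a connected smooth
domain containing $V$. A self-adjoint endomorphism $\xi$ of $(Q_j,k_j)|_W$ with
$D''\xi=0$ is parallel. The spaces of such $\xi$ therefore decrease and
stabilize as $W$ exhausts $U$. An element of the limiting space extends to a
Higgs endomorphism of $Q_j^{\vee\vee}$, and so is scalar by stability.

Fix $W$ so large that only constant scalars occur. Rellich's theorem gives
$\|\xi\|_{L^1(W)}\leq C\|D''\xi\|_{L^1(W)}$ for all self-adjoint $\xi$ with
$\int_W\tr\xi=0$. Choose constants $c_j(t)$ such that
$s_j'=s_j-c_j\Id$ satisfies $\int_W\tr s'_j=0$. By \eqref{eq:elem},
$|D''s'_j|^2_{k_j}\leq C(1+|s_j'|)\,\fn(h)$. Hence
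\[
 \|s_j'\|_{L^1(W)}\leq C\cN(t)^{1/2}\bigl(1+\|s'_j\|_{L^1(W)}\bigr)^{1/2},
\]
and $\|s_j'\|_{L^1(W)}\to0$ by Proposition~\ref{prop:decay}.

Consider now any path of metrics $h_u$, and put $\xi_u=h_u^{-1}\partial_uh_u$.
Its Chern--Simons form is
\[
 2\int\tr(\partial_{h_u}\xi_u\wedge\Theta_{h_u})\,du
 =2\,\partial\int\tr(\xi_u\Theta_{h_u})\,du .
\]
Along $h_u=k_je^{us_j'}$, which ends at a constant multiple of $h_j$, we have
\[
 \partial_u\tr(s_j'\Theta_{h_u})
 =\tfrac12\db\partial\tr(s_j')^2-\tr(\db s'_j\wedge\partial_{h_u}s'_j).
\]
The first term on the right is $\partial$-closed. So this path contributes
$\partial S_t^{(j)}$, where
\[
 S_t^{(j)}=2\tr(s_j'\Theta_{k_j})
 -2\int_0^1(1-u)\tr(\db s'_j\wedge\partial_{h_u}s'_j)\,du .
\]

It remains to pass from $\bigoplus\nabla_{h_j}$ to $\nabla_h$, which we do one
extension at a time. Let $\beta_j$ be the $(0,1)$ part of
$(\gamma_{ij})_{i<j}$. On $\cE_j$, first add $\beta_j$ linearly to
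$\nabla_{\cE_{j-1}}\oplus\nabla_{h_j}$. This path has zero Chern--Simons form,
since its connections are upper triangular and $\beta_j$ is strictly so.

Then follow the Chern connections of $he^{uP_{j-1}}$ for $-\infty<u\leq0$.
These have off-diagonal part $\beta_j-e^u\beta_j^*$, and
\[
 \tr(P_{j-1}\Theta_u)=\tr\Theta_{\cE_{j-1}}-e^u\tr(\beta_j\wedge\beta_j^*).
\]
The form $\tr\Theta_{\cE_{j-1}}$ is closed, so the contribution is
$-2\partial\tr(\beta_j\wedge\beta_j^*)$. We can therefore take
\[
 S_t=\sum_j\bigl(S_t^{(j)}-2\tr(\beta_j\wedge\beta_j^*)\bigr).
\]
On $V$ we have $|S_t|\leq C(\fn(h(t))+\sum|s_j'|)$, and this tends to zero in
$L^1$.
\end{proof}

\begin{proposition}\label{prop:frames}
Every $x\in U$ has a neighborhood $B$ with the following property. For all
large $t$, there is a holomorphic frame of $\cE|_B$ in which the matrices of
$h(t)^{\pm1}$ and $\theta$ are bounded in every $C^\nu$, uniformly in $t$.
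\end{proposition}

\begin{proof}
\emph{An $L^p$ curvature bound.} Fix $p>2n$. We claim that
$\Theta_{h(t)}$ is bounded in $L^p$ near $x$ for large $t$. For $n=1$ this is
Lemma~\ref{lem:higgs}. For $n\geq2$, recall that a Chern curvature satisfies
\begin{equation}\label{eq:HR}
 \tr(\Theta\wedge\Theta)\wedge\frac{\omega^{n-2}}{(n-2)!}
 =(|\Theta|^2-|\Lambda\Theta|^2)\,dV .
\end{equation}
By Lemma~\ref{lem:BC}, $\tau_t\to0$ as currents on $U$. Test against a cutoff
function supported in $B_{2r}(x)$ and use Lemma~\ref{lem:higgs}. For all small
$r$ this gives
\begin{equation}\label{eq:small}
 \limsup_{t\to\infty}\ r^{4-2n}\int_{B_r(x)}|\Theta_{h(t)}|^2\leq Cr^4 ,
\end{equation}
with $C$ independent of $r$.

We now use Uhlenbeck's estimate for connections with curvature of type $(1,1)$;
see \cite[Section~5]{UY} and \cite[Section~6.2, Theorem~12]{DonU}. Given $C_1$,
there are $\varepsilon_0,r_0>0$ with the following property. Suppose that
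$r\leq r_0$, that $|\Lambda\Theta|\leq C_1$ on $B_r(x)$, and that
$r^{4-2n}\int_{B_r(x)}|\Theta|^2\leq\varepsilon_0$. Then
$\|\Theta\|_{L^p(B_{r/4}(x))}$ is bounded independently of the connection. By
\eqref{eq:small}, this applies for one fixed small $r$ and all large $t$. The
claim follows.

\emph{Holomorphic frames.} Rescale a much smaller coordinate ball, independent
of $t$, to the unit ball. The $L^p$ norm of the curvature becomes as small as
we wish. Uhlenbeck's gauge theorem \cite[Theorem~B]{Weh} gives an
$h(t)$-unitary frame in which the connection matrix is small in $W^{1,p}$,
hence in $C^0$. Its $(0,1)$ part $\alpha$ satisfies
$\db\alpha+\alpha\wedge\alpha=0$.

On the closed unit ball there are linear operators $T$, bounded in the supremum
norm, such that $\varphi=\db T\varphi+T\db\varphi$ for every continuous
$(0,1)$-form $\varphi$ with continuous $\db\varphi$ \cite[Chapter~2]{HL}. Put
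$G_0=\Id$ and $G_{i+1}=\Id-T(\alpha G_i)$. As $\alpha$ is small, the $G_i$
converge uniformly to a matrix $G$ with $|G-\Id|\leq1/2$. The errors
$\rho_i=\db G_i+\alpha G_i$ satisfy
\[
 \rho_{i+1}=\alpha(G_{i+1}-G_i)-T(\alpha\wedge\rho_i),
\]
so they tend to zero. Thus $G$ defines a holomorphic frame in which
$h(t)^{\pm1}$ is uniformly bounded.

By \eqref{eq:tame}, $h(t')^{\pm1}$ is uniformly bounded in the same frame for
$|t'-t|\leq1$. So is $\theta$, by Lemma~\ref{lem:higgs}. Now apply
Lemma~\ref{lem:interior}.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\subsection{Convergence and identification of the limit}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (4) is contained in Lemma~\ref{lem:identities} and
Proposition~\ref{prop:decay}. The last estimate in \eqref{eq:decay}, with
$\delta=0$, bounds the length of the flow on $[t,\infty)$. So the flow has an
$L^2$ limit $(A_\infty,\theta_\infty)$, and (1) holds.

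In the frames of Proposition~\ref{prop:frames}, the tensors $\nabla_h\Phi$ and
$[\Phi,\theta]$ are bounded in every $C^\nu$. Their $L^2$ norms are at most
$C\cI^{1/2}$. By interpolation, their $C^\nu$ norms on a smaller ball are at
most $C_{\nu,\delta}\cI^{(1-\delta)/2}$ for every $0<\delta\leq1/4$. The
isometry $g(t)$ and \eqref{eq:ymh} therefore give, for compact $V\subset U$ and
large $t$,
\begin{equation}\label{eq:velocity}
 \sup_V\bigl(|\nabla_{A(t)}^\nu\dot A|+|\nabla_{A(t)}^\nu\dot\theta|\bigr)
 \leq C_{V,\nu,\delta}\,\cI(t)^{(1-\delta)/2}.
\end{equation}
The right side is integrable by \eqref{eq:decay}. Taking $\nu=0$ shows that
$A(t)$ converges uniformly on $V$.

Suppose inductively that $A(t)-A(1)$ is bounded in $C^{\nu-1}(V)$. Then
\eqref{eq:velocity} also holds with $\nabla_{A(1)}$ in place of
$\nabla_{A(t)}$. Integrating from $t$ to $\infty$ gives convergence in
$C^\nu(V)$ at the rate $t^{-(1-3\delta)/2}\log t$. Since $\delta$ is arbitrarily
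small, this proves (2). In particular, the limit is a smooth Higgs pair.

For (3), let $\Gamma_t:(\Gr|_U,k)\to(\cE|_U,h(t))$ be the isometry obtained by
composing $\bigoplus e^{-s_j/2}$ with the orthogonal splitting. Put
$\alpha_t=\Gamma_t^{-1}D''\Gamma_t-D''_{\Gr}$. Its off-diagonal part has norm
$|\gamma|_h$. Its $j$th diagonal block is $e^{s_j/2}D''(e^{-s_j/2})$. In an
eigenframe of $s_j$, the entries of this block are
\[
 -\frac12\int_0^1e^{ux_{ab}/2}du\;(D''s_j)_{ab}.
\]
Thus \eqref{eq:elem} gives $|\alpha_t|_k^2\leq\fn(h(t))$, and $\alpha_t\to0$ in
$L^2$.

Consider the isometries $u_t=g(t)\Gamma_t:(\Gr|_U,k)\to(\cE|_U,h_0)$, and let
$\theta_{\Gr}$ be the Higgs field of $\Gr$. A unitary connection is determined
by its $(0,1)$ part. Together with (1), this shows that
\[
 \nabla_{A_\infty}\circ u_t-u_t\circ\nabla_k\to0,\qquad
 \theta_\infty u_t-u_t\theta_{\Gr}\to0\qquad\text{in }L^2 .
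\]
Hence the $u_t$ are bounded in $W^{1,2}_{\mathrm{loc}}$. A sequence of them
converges in $L^2_{\mathrm{loc}}$ and almost everywhere. The limit is unitary
and parallel, hence smooth, and it intertwines the Higgs fields. This is the
required isomorphism. Finally, a reflexive sheaf on the normal space $X$ is the
direct image of its restriction to $U$. So the reflexive extension of the limit
is $\Gr^{\vee\vee}$.
\end{proof}

Any limit taken along a sequence of times in local unitary gauges is isomorphic
to this one on their common domain. Indeed, the gauges relate two smoothly
convergent sequences of connections, so they subconverge smoothly. Thus
Theorem~\ref{thm:main} contains \cite[Theorem~1.1]{JZ}.

\subsection{The bubbling set and its multiplicities}

\begin{proof}[Proof of Theorem~\ref{thm:bubble}]
(1) Some $\cE_j$ fails to be a subbundle of $\cE$ at $x$. Let $\iota$ be the
image in $\bigwedge^{\rank\cE_j}\cE$ of a local generator of $\det\cE_j$. Then
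$\iota(x)=0$. Otherwise $\iota$ would define a subbundle near $x$, which would
equal $\cE_j$ because both are saturated and they agree generically.

Put $M=1+\sup_W|\Theta_{h(t)}|$. For a constant $C_1$ independent of $t$,
\[
 T=\ii\partial\db\log|\iota|^2_{h(t)}+C_1M\omega
\]
is a closed positive $(1,1)$-current near $x$. It puts no mass on $\Sigma$,
which has codimension at least two. On $U$, the Gauss--Codazzi formula gives
\[
 \Lambda T=|\db P_j|^2-\tr(P_j\ii\Lambda\Theta_h)+nC_1M\leq\fn(h(t))+CM .
\]
Since $\iota(x)=0$, the Lelong number of $T$ at $x$ is at least that of
$\ii\partial\db\log|z|^2$. Lelong's monotonicity formula in a fixed chart and
\eqref{eq:decay} therefore give
\[
 r^{2n-2}\leq C_2\bigl(Mr^{2n}+t^{-1}(\log t)^2\bigr),\qquad0<r\leq r_0 ,
\]
with $C_2$ and $r_0$ independent of $t$. For large $t$, choose $r$ with
$r^{2n-2}=2C_2t^{-1}(\log t)^2$. Then $M\geq(2C_2r^2)^{-1}$, which proves (1).

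\smallskip
(2) For smooth $X$, the estimates of \cite{LZZ16}, as stated in
\cite[Proposition~3.3]{JZ}, give
\begin{equation}\label{eq:global}
 \sup_{t\geq1}\bigl(\|\Theta_{h(t)}\|_{L^2}+\|\Lambda\Theta_{h(t)}\|_{L^\infty}
 +\|\theta\|_{L^\infty(h(t))}\bigr)<\infty .
\end{equation}
By Theorem~\ref{thm:main} and Fatou's lemma, $k$ satisfies the same bounds. By
\cite[Theorem~2]{BS} and elliptic regularity, each $k_j$ then extends smoothly
over the locally free locus of $Q_j^{\vee\vee}$; see the proof of
\cite[Proposition~6.1]{JZ}.

The forms $\tau_t$ are bounded in $L^1(X)$. They are smooth and closed outside
the singular sets of the reflexive sheaves $\cE$ and $\Gr^{\vee\vee}$, which
have complex codimension at least three. Hence $d\tau_t$ is a locally flat
current of dimension $2n-5$ supported on a set of real dimension at most
$2n-6$. It vanishes by \cite[4.1.20]{Fed}.

Let $T$ be any weak limit of $\tau_t$ along a sequence $t\to\infty$. It is a
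closed $(2,2)$-current of order zero, and by Lemma~\ref{lem:BC} it is supported
in $\Sigma$. The support theorems \cite[Chapter~III, Section~2]{Dem} give
$T=\sum c_i[Z_i]$. We show that $c_i=8\pi^2m_i$.

Near a general point of $Z_i$, choose coordinates
$(z',z'')\in\mathbb C^2\times\mathbb C^{n-2}$ with $\Sigma=\{z'=0\}$. There the
reflexive sheaves $\cE_j$ and $Q_j^{\vee\vee}$ are locally free, and
\begin{equation}\label{eq:complex}
 0\to\cE_{j-1}\to\cE_j\to Q_j^{\vee\vee}
\end{equation}
resolves $\mathcal T_j=Q_j^{\vee\vee}/Q_j$. The quotients of the filtration of
$\mathcal T_j$ by powers of the ideal of $Z_i$ are generically free over $Z_i$.
So we may also assume that $\mathcal T_j$ is flat over the $z''$-space. On each
slice $B=\{z''=\text{const}\}$, the complexes \eqref{eq:complex} then resolve
sheaves supported at the origin, of total length $m_i$.

The orthogonal splitting identifies $\cE$ with $\Gr^{\vee\vee}$ on
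$B\setminus0$, and so defines a relative class
$\vartheta=[\cE]-[\Gr^{\vee\vee}]\in K(B,B\setminus0)$. The sum of the classes
of the complexes \eqref{eq:complex} is $-\vartheta$. By the local Riemann--Roch
formula \cite{AH}, the relative class $\mathrm{ch}_2$ of a resolution of a
sheaf supported at the origin integrates to the length of that sheaf. Hence
$\int\mathrm{ch}_2(\vartheta)=-m_i$.

Let $\zeta(z')$ be a cutoff function equal to $1$ near the origin. Let
$\varphi(z'')$ be a compactly supported form of top degree and integral $1$.
Take $S_t$ from Lemma~\ref{lem:BC}, with $V$ the support of
$d\zeta\wedge\varphi$. Since $\partial S_t$ is a Chern--Simons form,
$\zeta\tau_t+d\zeta\wedge\partial S_t$ represents
$-8\pi^2\mathrm{ch}_2(\vartheta)$ on each slice. Fubini's theorem gives
\[
 \int_X\zeta\tau_t\wedge\varphi+\int_Xd\zeta\wedge\partial S_t\wedge\varphi
 =8\pi^2m_i .
\]
After integration by parts, the second term is bounded by
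$C\|S_t\|_{L^1(V)}$, so it tends to zero. Thus $c_i=8\pi^2m_i$. The limit $T$
is therefore independent of the sequence, and
$\tau_t\rightharpoonup8\pi^2\sum m_i[Z_i]$.

By \eqref{eq:global} and dominated convergence,
$|\Lambda\Theta_{A(t)}|^2\to|\Lambda\Theta_{A_\infty}|^2$ in $L^1$. So
\eqref{eq:HR} gives the asserted limit for the term $|\Theta_{A(t)}|^2dV$.

It remains to show that $|\partial_A\theta(t)|^2$ does not concentrate on
$\Sigma$. Let $f\geq0$ be a cutoff function in a coordinate ball of $X$. By
\eqref{eq:bochner} and \eqref{eq:global}, on the part of its support lying in
$U$ we have
\[
 |\partial_h\theta_\alpha|^2\leq\tfrac12\Delta|\theta_\alpha|^2+C,\qquad
 |\theta_\alpha|\leq C .
\]
Integrate against $f(\chi_{L'}-\chi_L)$ with $L'>L$, and let $L'\to\infty$.
This gives
\[
 \int f(1-\chi_L)|\partial_h\theta|^2
 \leq C\int\bigl(|\Delta\chi_L|+|d\chi_L|+1-\chi_L\bigr).
\]
The right side is independent of $t$ and tends to zero as $L\to\infty$.
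Combined with the smooth convergence on $U$, this shows that
$|\partial_A\theta(t)|^2$ converges in $L^1(X)$ to
$|\partial_{A_\infty}\theta_\infty|^2$.
\end{proof}

\end{document}
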